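# Quantitative homogenization of random surface energies in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ferromagnetic (minimal cut) energies on random graphs in $\mathbb R^d$, $d\ge2$. Examples are the Poisson–Delaunay graph, supercritical random geometric graphs and supercritical percolation clusters. We prove that the cell formula for the surface tension converges at rate $R^{-1+1/d}$, up to logarithms, in every direction, and we prove $\Gamma$-convergence with an algebraic error. For isotropic graphs, nearly flat ground-state interfaces are Lipschitz graphs above a polylogarithmic scale. From this we deduce, for isotropic graphs and $d\ge3$, the rate $R^{-1+\varepsilon}$, which is that of the boundary layer, and the bound $1/2$ on the roughness exponent.

## 1. Setting and results

Put $n=d-1$, $Q_R=(-R/2,R/2)^d$ and $\ell_p(x)=p\cdot x$. Write $x=(x',x_d)$, and let $A^r$ be the open $r$-neighbourhood of $A$.

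Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d. with values in a Polish space. Suppose $\omega$ determines, measurably and $\mathbb Z^d$-equivariantly, a graph with locally finite vertex set $V\subset\mathbb R^d$ and edge weights $J_e>0$. Edges are identified with closed segments. The graph is **admissible** if there are $\kappa\ge1$ and events $\Omega_b$, $b\in\mathbb N$, with $\mathbb P(\Omega_b^c)\le\kappa\exp(-b^{1/\kappa})$, such that:

- **(H1)** On $\Omega_b$, the ball $B_b$ contains between $1$ and $b^\kappa$ vertices. The edges meeting $B_b$ have length at most $b$, weight at least $b^{-\kappa}$, and total weight at most $b^\kappa$.
- **(H2)** On $\Omega_b$, any two vertices in $B_b$ are joined by a path inside $B_{\kappa b}$.
- **(H3)** If $\omega,\omega'\in\Omega_b$ agree on $\mathbb Z^d\cap B_{\kappa b}$, they have the same vertices in $B_b$ and the same weighted edges meeting $B_b$.

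The graph is **isotropic** if its law is invariant under all rigid motions. Section 7 checks that the following graphs are admissible. The first two are isotropic.

1. The Delaunay graph of a Poisson process, with $J_e=1$.
2. The infinite cluster of the Poisson random geometric graph with any fixed supercritical radius, with $J_e=1$.
3. The infinite cluster of positive edges of $\mathbb Z^d$, for i.i.d. weights in $\{0\}\cup[c,\infty)$, $c>0$, with an exponential moment and $\mathbb P(J_e>0)>p_c$.

For $u:V\to\mathbb R$ define
$$E(u;A)=\sum_{e=[v,v'],\ e\cap A\ne\emptyset}J_e|u(v)-u(v')|,\qquad m(A,g)=\min\{E(u;A):u=g\text{ on }V\setminus A\}.$$
Call $u$ *binary* if it is $\{0,1\}$-valued, and a *ground state* in $A$ if $E(u;A)=m(A,u)$. Let $\bar u$ be the extension of $u$ that is constant on Voronoi cells. For binary $u$, the *interface* $\Gamma(u)$ is the common boundary of the two phases of $\bar u$. We write $f_L=f*\rho_L$, where $\rho_L$ is a standard mollifier on $\mathbb R^d$ supported in $B_L$.

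**Conventions.** Constants $C$ depend only on the model and on fixed parameters. Given a large integer $N$, the letter $K$ denotes a quantity $C(\log N)^C$, which may change from line to line. We write $X\lesssim Y$ for $X\le KY$. A hypothesis "$r\ge K$" means that $r$ exceeds a suitable such quantity. "With overwhelming probability" (w.o.p.) means with probability at least $1-C\exp(-(\log N)^2/C)$.

**Theorem A (rate for the surface tension).** *For every admissible graph there is a norm $\sigma$ with the following property. Let $Q$ be any cube of side $R\ge2$ with a face normal to the unit vector $\nu$. Let $H$ be the half-space with normal $\nu$ that bisects $Q$. Then*
$$-CR^{d-2}\le \mathbb E\,m(Q,1_H)-\sigma(\nu)R^{d-1}\le CR^{d-2+1/d}(\log R)^C .$$
*Moreover, with $N=\lceil R\rceil$, we have $|m-\mathbb Em|\lesssim R^{(d-1)/2}$ w.o.p.*

**Theorem B (quantitative $\Gamma$-convergence).** *W.o.p. the following hold for all $L\in[K,N]$ and all Borel sets $A\subset Q_{2N}$.*

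*(a) Every $u:V\to\mathbb R$ satisfies*
$$\int_A\sigma(\nabla\bar u_L)\le(1+KL^{-1/4})E(u;A^{CL}),\qquad \|\bar u-\bar u_L\|_{L^1(A)}\lesssim L\,E(u;A^{CL}).$$

*(b) For every $f\in BV_{\rm loc}(\mathbb R^d)$ there is $u:V\to\mathbb R$, independent of $A$, with*
$$E(u;A)\le(1+KL^{-1/4})\int_{A^{CL}}\sigma(Df),\qquad\|\bar u-f\|_{L^1(A)}\le CL\,|Df|(A^{CL}).$$

*Consequently, almost surely, the functionals $\varepsilon^{d-1}E(u;\mathbb R^d)$ on binary $u$ are equicoercive and $\Gamma$-converge to $F\mapsto\int_{\partial^*F}\sigma(\nu_F)\,d\mathcal H^{d-1}$, for the convergence $\bar u(\cdot/\varepsilon)\to1_F$ in $L^1_{\rm loc}$.*

In the isotropic case $\sigma=\tau|\cdot|$ with $\tau>0$.

**Theorem C (large-scale regularity).** *Let the graph be admissible and isotropic.*

*(i) For each $\delta>0$ there is $\varepsilon>0$ such that the following holds w.o.p. If $u$ is a binary ground state in $Q_N$ with $\int_{Q_N}|\bar u-1_{\{x_d>0\}}|\le\varepsilon N^d$, then there is a $\delta$-Lipschitz $h:\mathbb R^n\to\mathbb R$ such that*
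$$\bar u(x)=1_{\{x_d>h(x')\}}\quad\text{for all }x\in Q_{N/2}\text{ with }|x_d-h(x')|\ge K .$$
*All binary minimizers of $m(Q_N,1_{\{x_d>0\}})$ satisfy the hypothesis.*

*(ii) If $d\le7$, there is $\alpha>0$ such that, almost surely, every binary $u$ that is a ground state in all bounded sets satisfies $\Gamma(u)\subset\{|x\cdot\nu|\le C_u(1+|x|)^{1-\alpha}\}$ for some unit vector $\nu$ and some $C_u<\infty$.*

**Theorem D (boundary-layer rate and roughness).** *Let the graph be admissible and isotropic, let $d\ge3$, and let $\varepsilon>0$. Then, for $R\ge2$,*
$$\big|\mathbb E\,m(Q_R,1_{\{x_d>0\}})-\tau R^{d-1}\big|\le C_\varepsilon R^{d-2+\varepsilon}.$$
*Moreover, w.o.p., for every binary minimizer of $m(Q_N,1_{\{x_d>0\}})$, the function $h$ of Theorem C (with $\delta=1/(20d)$) satisfies*
$$N^{-n}\int_{(-N/4,N/4)^n}|h(x+y)-h(x)|^2\,dx\lesssim|y|^{1+\varepsilon}\qquad\text{for }1\le|y|\le N^{1/(10d)}.$$

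The exponent $d-2$ is the natural limit. Counting also the edges that meet $Q_{R+2}$ but not $Q_R$ changes no minimizer, yet it changes the expected energy by order $R^{d-2}$. I do not claim that the exponent in Theorem A is optimal for anisotropic graphs.

### Previous results

Braides and Piatnitski [BP] proved $\Gamma$-convergence, without a rate, for the Poisson–Delaunay graph in $d=2$. Their proof identifies interfaces with paths, and they left higher dimensions open. Theorem B settles all dimensions. Qualitative limits were known on $\mathbb Z^d$ [Ke, Zh, RT, CT], on uniformly discrete random lattices [ACR], and in the continuum [CDSZ].

Fluctuations of minimal cuts around their mean are estimated in [Zh, RT, BR, DG]. For the deterministic error $\mathbb Em-\sigma R^{d-1}$, Alexander's theory [Al] gives $R^{1/2}\log R$ for paths, and hence for planar cuts. Theorem A has the same power when $d=2$, and I claim no better exponent there; see [BSS, AB] for recent progress on rotationally invariant path models. Bach and Ruf [BR] explain that Alexander's method does not adapt to $d\ge3$. They single out the deterministic error, and rates for minimizers, as open problems. I know of no published rate for $d\ge3$. I recall that Agresti, Clozeau and Fischer have announced in talks quantitative estimates for the cell formula in random fracture models. I have not seen a written version and cannot compare exponents.

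On the geometric side, Bassan, Gilboa and Peled [BGP] prove localization on $\mathbb Z^d$, $d\ge4$, for weak disorder and an axis direction. Dembin, Elboim, Hadas and Peled [DEHP] bound the roughness in a model where the surface is assumed to be a graph with quadratic energy. For surfaces in three dimensions their upper bound on the exponent is $1/2$, and it is smaller in higher dimensions. Theorem D gives $1/2$, at mesoscopic scales, for true minimal cuts, with overhangs allowed and with no smallness assumption. Theorem C(ii) is an analogue for hypersurfaces of the directedness of geodesics [HN].

### The idea

The expected cell energy is a convex function of the boundary datum. Up to a small error, the trace of a cut on the boundary of a window has little entropy. Concentration therefore lets us replace the random cell energy by its expectation for all relevant traces at once. We then average over translates of the window. The averaged trace is nearly affine, so Jensen's inequality gives a lower bound that matches the subadditive upper bound.

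This step plays the role of Alexander's convex hull approximation, and it needs none of the uniform convexity used in [AS]. The subsequent scheme (first rate, large-scale regularity, improved rate) is borrowed from elliptic homogenization [AL, AS, AKM].

## 2. Preliminaries

### Deterministic properties

Let $A$ be bounded and open. The map $g\mapsto m(A,g)$ is a seminorm that vanishes on constants, and
$$E(u;A)=\int E(1_{\{u>t\}};A)\,dt,\qquad m(A,g)=\int m(A,1_{\{g>t\}})\,dt. \tag{2.1}$$
In the second identity, "$\ge$" follows from the first. The inequality "$\le$" is the triangle inequality, since only finitely many values of $g$ matter. In particular, binary data have binary minimizers.

Testing with $u=0$ in $A$ gives
$$m(A,g)\le\sum_{e\cap\partial A\neq\emptyset}J_e\sum_{v\text{ endpoint of }e,\ v\notin A}|g(v)|. \tag{2.2}$$
If the $A_i$ are disjoint open subsets of $A$, then
$$m(A,g)\le\sum_i m(A_i,g)+E\Big(g;\bar A\setminus\bigcup_iA_i\Big). \tag{2.3}$$
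To see this, use a minimizer $u_i$ in each $A_i$ and $g$ elsewhere. On an edge from $v\in A_i$ to $v'\in A_j$ with $i\ne j$, use
$$|u_i(v)-u_j(v')|\le|u_i(v)-g(v')|+|g(v')-g(v)|+|g(v)-u_j(v')|.$$

### Moments and the good event

By (H1), the total weight and the maximal length of the edges meeting a unit ball have uniformly bounded moments of all orders. Hence
$$\mathbb E\,E(\ell_p;A)\le C|p||A^1|,\qquad \mathbb E\,E(g;A)\le C\int_{A^1}(1+\operatorname{dist}(x,S))^{-2d}dx, \tag{2.4}$$
where $g$ is any binary function that is constant on each side of a slab or hyperplane $S$. By (2.2), moving a half-space datum a bounded distance changes $\mathbb Em(A,\cdot)$ by at most $C$ times the same integral over $(\partial A)^1$.

Fix $b=\lceil(\log N)^{2\kappa}\rceil$. Let $G$ be the event that all translates of $\omega$ by points of $\mathbb Z^d\cap B_{N^2}$ lie in $\Omega_b\cap\Omega_{20b}$. It holds w.o.p. All pathwise statements below are made on $G$ and concern sets inside $B_{N^{3/2}}$. By Cauchy–Schwarz, $G^c$ contributes $O(1)$ to expected energies on such sets when the data are polynomially bounded. So bounds proved on $G$ pass to expectations.

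On $G$, edges have length at most $b$ and weight $\gtrsim1$. Every ball of radius $2b$ contains a vertex. Every unit ball contains $\lesssim1$ vertices and meets edges of total weight $\lesssim1$. By (H2),
$$\operatorname{osc}_{B_{10b}(x)}\bar u\lesssim E(u;B_{Cb}(x)). \tag{2.5}$$
A unit ball meets $\lesssim1$ Voronoi cells, and they are convex. Summing (2.5) over unit balls gives
$$|D\bar u|(A)\lesssim E(u;A^{Cb}),\qquad\sum_{v\in V\cap A}|u(v)|\lesssim\int_{A^1}|\bar u|+E(u;A^{Cb}). \tag{2.6}$$

### Concentration

Let $\lambda=C_0b$, with $C_0$ a large constant.

**Lemma 1.** *Let $A$ be open and convex and let $g:\mathbb R^d\to\{0,1\}$, both deterministic. Let $\Sigma$ be the set of $x\in\partial A$ such that $g$ is not constant on $B_{3\lambda}(x)$. Put $\beta=|\Sigma^1|$ and $X=(m(A,g)+\beta+1)^{1/2}$. Then, for $t\ge1$,*
$$\mathbb P\big(G\cap\{|X-(\mathbb EX^2)^{1/2}|\ge Kt\}\big)\le Ce^{-t^2}.$$
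*In particular, if $r\ge1$ and $m+\beta\lesssim r^n$ on $G$, then $|m-\mathbb Em|\lesssim t\,r^{n/2}$ on $G$, outside an event of probability $Ce^{-t^2}$.*

*Proof.* Let $\omega,\omega'\in G$ and let $u$ be a binary minimizer for $\omega$. Let $F$ be the union of $\Sigma$ and the edges that meet $A$ and are cut by $u$. Define a competitor $u'$ for $\omega'$ by $u'=\bar u$ in $A$ and $u'=g$ outside.

Suppose an edge $e'$ of $\omega'$ contains a point $x\in A$ with $\operatorname{dist}(x,F)>2\lambda$. We claim that $u'$ does not cut $e'$. No edge cut by $u$ meets $B_\lambda(x)$: such an edge would have to avoid $A$, so it would be cut by $g$, and this would produce a point of $\Sigma$ within $\lambda$ of $x$. By (2.5), $\bar u$ is constant on $B_{10b}(x)$. This proves the claim if both endpoints of $e'$ lie in $A$.

Otherwise $e'$ meets $\partial A\setminus\Sigma$, so $g$ is constant on $B_{10b}(x)$ too. By convexity, $B_{10b}(x)\setminus A$ contains a ball of radius $2b$, hence a vertex of $\omega$. There $u=g$, so the two constants agree, and the claim follows.

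If $\omega=\omega'$ on $B_\lambda(x)$, then by (H3) $e'$ is also an edge of $\omega$ and contributes equally to both energies. Hence, with $Z=\mathbb Z^d\cap F^{4\lambda}$,
$$m(\omega')\le m(\omega)+K\,\#\{z\in Z:\omega_z\ne\omega'_z\},\qquad |Z|\lesssim X(\omega)^2 .$$

Talagrand's inequality [Ta, Theorem 4.1.1] states that, for a product measure, $\mathbb P(\mathcal A)\,\mathbb P(d_T(\cdot,\mathcal A)\ge t)\le e^{-t^2/4}$, where
$$d_T(\omega,\mathcal A)=\sup_{\|\alpha\|_2\le1}\ \inf_{\omega'\in\mathcal A}\sum_z\alpha_z1_{\{\omega_z\ne\omega_z'\}}.$$
We apply it to the coordinates in $B_{N^2}$, which determine $m$ on $G$. If $X(\omega)\le a$ and $X(\omega')\ge a+t$, then $m(\omega')-m(\omega)\ge2at$. Taking $\alpha=|Z|^{-1/2}1_Z$ gives
$$\mathbb P(G,\ X\le a)\,\mathbb P(G,\ X\ge a+t)\le e^{-t^2/K}.$$
So, conditionally on $G$, $X$ is sub-Gaussian at scale $K$ around its median. That median is within $K$ of $\mathbb E[X^2\mid G]^{1/2}$, and $\mathbb E[X^2\mid G]=\mathbb EX^2+O(1)$. ∎

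### Subadditivity

For a cube $Q$ of side $R$, in any position and orientation, define the seminorm $\sigma_Q(p)=R^{-d}\,\mathbb Em(Q,\ell_p)$.

**Lemma 2.** *As $R\to\infty$, $\sigma_Q$ converges to a seminorm $\sigma$ that does not depend on position or orientation, and $\sigma_Q(p)\ge\sigma(p)-C|p|/R$. If $Q,H$ are as in Theorem A and $R\ge C$, there is a cube $q$ of side $R/2-C$ with*
$$\sigma(\nu)R^n-CR^{n-1}\le\mathbb Em(Q,1_H)\le\sigma_q(\nu)R^n+CR^{n-1}. \tag{2.7}$$

*Proof.* Pack a cube $Q'$ of side $R'\gg R$ with $\mathbb Z^d$-translates of $Q$, leaving gaps of bounded width. By (2.3) and (2.4),
$$\sigma_{Q'}(p)\le\sigma_Q(p)+C|p|(1/R+R/R').$$
This proves the first sentence.

Let $\mu_Q(t)=\mathbb Em(Q,1_{H+t\nu})$. By (2.1), $R^d\sigma_Q(\nu)=\int\mu_Q(t)\,dt$. By (2.4), $\mu_Q\le CR^n$, and the range $|t|>R/2$ contributes at most $CR^n$ to the integral.

Take $Q'$ parallel to $Q$ and $|t|<R'/2-R$. Place lattice translates of $Q$ with centres within bounded distance of the plane at height $t$ in $Q'$. This gives
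$$\mu_{Q'}(t)\le(R'/R)^n(\mu_Q(0)+CR^{n-1})+CRR'^{\,n-1}.$$
Integrating in $t$ and letting $R'\to\infty$ gives the lower bound in (2.7).

Now let $q$ be parallel to $Q$, of side $r=R/2-C$. For each $|t|<r/2$, $Q$ contains $2^n$ disjoint lattice translates of $q$ whose planes at height $t$ lie within bounded distance of $\partial H$. Thus
$$\mu_Q(0)\le2^n\mu_q(t)+CR^{n-1}+CR^n(1+r/2-|t|)^{-2}.$$
Averaging over $|t|<r/2$ gives the upper bound. ∎

## 3. The averaging inequality

**Proposition 3.** *Let $Q$ be a cube with centre in $[0,1)^d$ and side $R\in[K,N]$. W.o.p., for all $L\in[R,N]$, all Borel $A\subset Q_{2N}$ and all $u:V\to\mathbb R$,*
$$\int_A\sigma_Q(\nabla\bar u_L)\le\big(1+KR^{-1+1/d}+KR/L\big)\,E(u;A^{CL}).$$

*Proof.* Put $a=3\lambda R^{1/d}$. Let $Y$ be a maximal $a$-separated subset of $\partial Q$, and write $y\sim y'$ if $|y-y'|\le10a$. This graph is connected and has bounded degree. Extend each $g\in\mathbb R^Y$ to $\mathbb R^d$ by its value at the nearest point of $Y$. Set
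$$k(g)=\sum_{y\sim y'}|g(y)-g(y')|,\qquad M(g)=\mathbb Em(Q,g).$$
The function $M$ is a deterministic seminorm.

**Step 1: uniform concentration.** We show that w.o.p., for all $z\in\mathbb Z^d\cap B_{CN}$ and all $g\in\mathbb R^Y$,
$$M(g)\le(1+a^{-n})\,m(z+Q,g(\cdot-z))+Ka^nk(g). \tag{3.1}$$
All three terms satisfy the coarea identity, so it suffices to treat binary $g$. If $k(g)=0$, then $g$ is constant and there is nothing to prove.

Since $Y$ is connected, a binary $g$ is determined, up to complementation, by its disagreeing pairs. So at most $N^{Ck}$ binary functions have $k(g)=k$. For each of them, $\Sigma$ is covered by $k$ pieces of $\partial Q$ of diameter $Ca$, so $\beta\le Ca^nk$. Apply Lemma 1 with $t^2=k(\log N)^2$, and take a union bound over $z$, $k$ and $g$. W.o.p.,
$$M(g)^{1/2}\le\big(m(z+Q,g(\cdot-z))+Ca^nk\big)^{1/2}+Kk^{1/2}.$$
Squaring and using Young's inequality with parameter $a^{-n}$ gives (3.1).

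**Step 2: coarse traces.** Given $u$ and $x\in\mathbb R^d$, put $z=\lfloor x\rfloor$ and define $g_x(y)=\bar u_a(x+y)$ for $y\in Y$. Let $\Lambda_z=(z+\partial Q)^{Ca}$. We claim that
$$a^nk(g_x)\lesssim E(u;\Lambda_z),\qquad m(z+Q,g_x(\cdot-z))\le E(u;z+Q)+KE(u;\Lambda_z). \tag{3.2}$$
For $y\sim y'$ we have $a^n|g_x(y)-g_x(y')|\le C|D\bar u|(B_{Ca}(z+y))$. With (2.6) this gives the first bound.

For the second, let $g=g_x(\cdot-z)$ and $\zeta=(1-\operatorname{dist}(\cdot,(z+Q)^c)/a)_+$. The competitor $u+\zeta(g-u)$ has energy at most
$$E(u;z+Q)+E(u;\Lambda_z)+E\big(g;(z+\partial Q)^a\big)+\frac Ka\sum_{v\in V\cap(z+\partial Q)^{2a}}|u(v)-g(v)|.$$
Near $z+\partial Q$, the function $g$ is constant on convex pieces of diameter $Ca$. The edges leaving one piece have total weight $\lesssim a^n$, so the third term is $\lesssim a^nk(g_x)$. By Poincaré's inequality and (2.6), applied to $u-g_x(y)$,
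$$\sum_{v\in V\cap B_{3a}(z+y)}|u(v)-g_x(y)|\lesssim a\,E(u;B_{Ca}(z+y)).$$
Summing over $y$ bounds the last term, and (3.2) follows.

Combining (3.1) and (3.2),
$$M(g_x)\le(1+a^{-n})E(u;z+Q)+KE(u;\Lambda_z). \tag{3.3}$$

**Step 3: Jensen's inequality.** Let $\tilde g_x=\int\rho_L(x-\xi)\,g_\xi\,d\xi$, so that $\tilde g_x(y)=(\bar u_L*\rho_a)(x+y)$. By convexity,
$$M(\tilde g_x)\le\int\rho_L(x-\xi)M(g_\xi)\,d\xi .$$
Put $p=\nabla\bar u_L(x)$ and $\Theta(x)=L^{-d}|D\bar u|(B_{CL}(x))$. On $B_{CR}(x)$ we have $|\nabla\bar u_L|\le C\Theta(x)$ and $|D^2\bar u_L|\le C\Theta(x)/L$. Hence, for every $\xi\in\mathbb R^d$,
$$|\tilde g_x(\xi)-\bar u_L(x)-p\cdot\xi|\le C\big(a+\operatorname{dist}(\xi,\partial Q)+R^2/L\big)\Theta(x).$$
By (2.2) and the moment bounds,
$$R^d\sigma_Q(\nabla\bar u_L(x))=M(\ell_p)\le M(\tilde g_x)+CR^n(a+R^2/L)\Theta(x).$$

Integrate over $x\in A$ and insert (3.3). An edge meets $z+Q$ for at most $R^d+KR^n$ lattice points $z$. It meets $\Lambda_z$ for $\lesssim aR^n$ of them. Also $\int_A\Theta\lesssim E(u;A^{CL})$ by (2.6). Therefore
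$$\int_A\sigma_Q(\nabla\bar u_L)\le\big(1+K(a^{-n}+a/R+R/L)\big)E(u;A^{CL}).$$
Our choice of $a$ gives the result. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem A.** By a lattice translation we may assume that $Q$ has centre in $[0,1)^d$, and we may assume that $R$ is large. Let $|p|=1$, $N=\lceil R^3\rceil$ and $L=R^2$. Let $u$ minimize $m(Q_N,\ell_p)$, and put $A=Q_{N+CL}$. On $\partial A$ we have $|\bar u_L-\ell_p|\le CL$. Hence
$$\Big|\frac1{|A|}\int_A\nabla\bar u_L-p\Big|\le \frac{CL}N,\qquad E(u;A^{CL})\le m(Q_N,\ell_p)+KLN^n\lesssim N^d. \tag{4.1}$$
Proposition 3 and Jensen's inequality give, w.o.p.,
$$\sigma_Q(p)\le N^{-d}m(Q_N,\ell_p)+KR^{-1+1/d}.$$
Taking expectations, $\sigma_Q(p)\le\sigma_{Q_N}(p)+C(\log R)^CR^{-1+1/d}$. Iterate along the scales $R,R^3,R^9,\dots$ to obtain
$$\sigma_Q(p)\le\sigma(p)+C(\log R)^CR^{-1+1/d}|p|. \tag{4.2}$$
With Lemma 2 this gives the bounds on the expectation. The fluctuation bound is Lemma 1 with $t=\log N$.

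Finally, (4.1) and (2.6) give $m(Q_N,\ell_p)\gtrsim N^d$ on $G$. Thus $\sigma_{Q_N}(p)\ge(\log N)^{-C}$ for large $N$. This exceeds the error in (4.2) for the cube $Q_N$, so $\sigma(p)>0$ and $\sigma$ is a norm. ∎

**Proof of Theorem B.** For (a), use Proposition 3 with $R=\lceil\sqrt L\rceil$, together with $\sigma\le(1+C/R)\sigma_Q$. Only polynomially many $R$ occur. The $L^1$ bound follows from (2.6).

For (b), keep this $R$. W.o.p., every cube $q\subset Q_{4N}$ of the grid $R\mathbb Z^d$ satisfies
$$m(q,\ell_p)\le R^d\big(\sigma(p)+KR^{-1/2}|p|\big)\quad\text{for all }p. \tag{4.3}$$
Indeed, $p\mapsto m(q,\ell_p)$ is $KR^d$-Lipschitz, so it suffices to treat $p$ in a $1/R$-net of the unit sphere. By (2.1) and (2.2),
$$m(q,\ell_p)=\sum_{j\in\mathbb Z}m(q,1_{\{\ell_p\ge j\}})+O(KR^n).$$
There are at most $CR$ nonzero terms. By Lemma 1, each is within $KR^{n/2}$ of its mean. Now (4.2) gives (4.3).

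In each $q$ let $u$ be a minimizer of $m(q,f_L)$, and let $u=f_L$ elsewhere. By truncation, we may assume that its values in $q$ lie between the extrema of $f_L$ on $q^{2b}$. Let $x_q$ be the centre of $q$ and put $\Theta_q=L^{-d}|Df|(B_{CL}(x_q))$. Taylor expansion at $x_q$, together with (2.2) and (4.3), gives
$$m(q,f_L)+E(f_L;\partial q)\le\int_q\sigma(\nabla f_L)+KR^d(R^{-1/2}+R/L)\Theta_q .$$
Also $|\bar u-f_L|\le CR\,\Theta_q$ on $q$. Sum over the cubes that meet $A^{2b}$, using the edgewise inequality that proves (2.3). Jensen's inequality for $\sigma(\nabla f_L)$ then gives (b).

For the last assertion take $N=\lceil\varepsilon^{-2}\rceil$ and $L=\varepsilon^{-1/2}$. By Borel–Cantelli, almost surely (a) and (b) hold for all small $\varepsilon$. If the rescaled energies are bounded, (a) shows that $\bar u_L(\cdot/\varepsilon)$ is bounded in $BV_{\rm loc}$ and that its difference from $\bar u(\cdot/\varepsilon)$ tends to $0$ in $L^1_{\rm loc}$. This gives compactness and, by lower semicontinuity, the liminf inequality.

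For the limsup inequality it suffices, by complementation and strict approximation, to treat bounded $F$. Apply (b) to $f=1_{F/\varepsilon}$. The resulting $u$ takes values in $[0,1]$ and vanishes outside $(F/\varepsilon)^{CL}$. By (2.1), some level $t\in(\eta,1-\eta)$ gives a binary function with energy at most $E(u;\mathbb R^d)/(1-2\eta)$. Letting $\eta\to0$ slowly yields a recovery sequence. ∎

## 5. Large-scale regularity

From now on the graph is isotropic, and $\gamma=1/(10d)$. We work on $G$ and on the event of Theorem B, with balls contained in $Q_{2N}$. By (2.2), a binary ground state in $B_r(x)$ satisfies $E(u;B_r(x))\lesssim r^n$.

**Lemma 4 (density).** *Let $u$ be a binary ground state in $B_r(y)$, with $y\in\Gamma(u)$ and $r\ge K$. Then each phase of $\bar u$ has volume $\gtrsim r^d$ in $B_r(y)$.*

*Proof.* Let $P(s)$ be the number of vertices in $B_s(y)$ with $u=1$. Then $P(3b)\ge1$. For $5b\le s\le r/2$, minimality and (2.2) give $E(u;B_s(y))\lesssim P(s+2b)-P(s)$. So $u^s=u1_{B_s(y)}$ satisfies
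$$1\lesssim E(u^s;\mathbb R^d)\lesssim P(s+2b)-P(s-2b).$$
By (2.6) and the isoperimetric inequality, $P(s)\lesssim E(u^s;\mathbb R^d)^{d/n}$. Hence $P^{1/d}$ increases by at least $1/K$ over each interval of length $4b$, and $P(r/2)\gtrsim r^d$. By (2.6) again, $P(r/2)\lesssim|\{\bar u=1\}\cap B_r(y)|+r^n$. This proves the claim for $r\ge K$. The other phase is symmetric. ∎

A set $F$ is a *$\Lambda$-minimizer* in a ball $B$ if $\operatorname{Per}(F;B)\le \operatorname{Per}(F';B)+\Lambda|F\triangle F'|$ whenever $F\triangle F'\Subset B$.

**Lemma 5 (approximation).** *Let $u$ be a binary ground state in $B_r(x)$, $r\ge K$. There is an $r^{-11/10}$-minimizer $F$ in $B_{r/2}(x)$ with $\|\bar u-1_F\|_{L^1(B_{r/2}(x))}\lesssim r^{d-1/10}$.*

*Proof.* All balls are centred at $x$. Put $L=r^{4/5}$, $\Lambda=r^{-11/10}$ and $B=B_{r/2}$. Let $f$ minimize
$$|Df|(\bar B)+\Lambda\int_B|f-\bar u|$$
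among $[0,1]$-valued functions equal to $\bar u_L$ outside $B$. Comparison with $\bar u_L$ gives
$$|Df|(\bar B)+\Lambda\|f-\bar u\|_{L^1(B)}\le|D\bar u_L|(\bar B)+K\Lambda Lr^n . \tag{5.1}$$
In particular $|Df|(B_{0.9r})\lesssim r^n$.

Let $u'$ be the function that Theorem B(b) associates with $f$. For $t\in(0.6r,0.8r)$, minimality gives $E(u;B_t)\le E(u';B_t)+m(B_t,u-u')$. So Theorem B yields
$$|D\bar u_L|(B_{t-CL})\le|Df|(B_{t+CL})+Kr^{n-1/5}+C\,m(B_t,u-u').$$
On $B_{0.85r}\setminus B$ we have $f=\bar u_L$, so the $L^1$ norm of $\bar u-\bar u'$ there is $\lesssim Lr^n$. By (2.2) and (2.6), the average of $m(B_t,u-u')$ over $t$ is $\lesssim Lr^{n-1}$. The same bound holds for the average of $|D\bar u_L|(B_{t+CL}\setminus B_{t-CL})$. Hence
$$|D\bar u_L|(\bar B)\le|Df|(\bar B)+Kr^{n-1/5}.$$
With (5.1) this gives $\|f-\bar u\|_{L^1(B)}\lesssim r^{d-1/10}$.

Since $\bar u$ is binary, $|f-\bar u|=\bar u+(1-2\bar u)f$ is affine in $f$. By the usual coarea argument, almost every set $F_t=\{f>t\}$, $0<t<1$, minimizes $\operatorname{Per}(F;B)+\Lambda\int_{F\cap B}(1-2\bar u)$ under compactly supported perturbations. It is therefore a $\Lambda$-minimizer. Finally $\int_0^1\|1_{F_t}-\bar u\|_{L^1(B)}dt=\|f-\bar u\|_{L^1(B)}$, so some such $F_t$ has the required property. ∎

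We use De Giorgi's theorem in the following form.

**(DG)** *There is $\varepsilon_0>0$ with the following property. Let $F$ be a $\Lambda$-minimizer in $B_1$, let $H$ be a half-space, and suppose $\eta=|(F\triangle H)\cap B_1|+\Lambda\le\varepsilon_0$. Then in $B_{1/2}$, $F$ is the epigraph over $\partial H$ of a function with $C^{1,1/4}$ norm at most $C\eta$.*

The graph representation follows from compactness and the small-excess theorem [Ma, Chapters 21–22 and Theorem 26.3]. The bound linear in $\eta$ is the interior Schauder estimate for the mean curvature equation, whose right side is bounded by $\Lambda$.

**Lemma 6 (iteration).** *There are constants $\theta\in(0,1/4)$ and $\varepsilon_1>0$ with the following property. Let $u$ be a binary ground state in $B_{r_0}(x)$, and put $r_j=\theta^jr_0$. For a half-space $H_j$ with inner normal $\nu_j$, write $\varphi_j=r_j^{-d}\|\bar u-1_{H_j}\|_{L^1(B_{r_j}(x))}$. If $H_0$ is given with $\varphi_0\le\varepsilon_1$, then for all $r_j\ge K$ there are $H_j$ with*
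$$\varphi_j\le2^{-j}\varphi_0+Kr_j^{-\gamma},\qquad|\nu_j-\nu_0|\le C\varphi_0+Kr_j^{-\gamma},$$
$$\operatorname{dist}(y,\partial H_j)\le(C\varphi_0+Kr_j^{-\gamma})\,r_j\quad\text{for }y\in\Gamma(u)\cap B_{r_j/8}(x).$$

*Proof.* Given $H_j$, take $F$ from Lemma 5 at scale $r_j$, and rescale $B_{r_j/2}(x)$ to $B_1$. Then (DG) applies with $\eta_j\le C\varphi_j+Kr_j^{-1/10}$, provided this is at most $\varepsilon_0$. Let $H_{j+1}$ be bounded by the tangent plane of the graph over the projection of $x$. Then
$$\varphi_{j+1}\le C\theta^{1/4}\eta_j+K\theta^{-d}r_j^{-1/10},\qquad|\nu_{j+1}-\nu_j|\le C\eta_j .$$
Fix $\theta$ so that $\varphi_{j+1}\le\varphi_j/2+Kr_j^{-1/10}$. If $\varepsilon_1$ is small, the condition $\eta_j\le\varepsilon_0$ persists as long as $r_j$ exceeds a suitable power of $\log N$. Summing gives the first two bounds.

By Lemmas 4 and 5, a ball of radius $Kr_j^{1-\gamma}$ centred at $y\in\Gamma(u)\cap B_{r_j/8}(x)$ meets both $F$ and its complement in positive measure. In $B_{r_j/4}(x)$, $\partial F$ lies within $C\eta_jr_j$ of $\partial H_j$. This gives the third bound. ∎

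**Proof of Theorem C(i).** Let $\Gamma=\Gamma(u)\cap Q_{N/2}$. Apply Lemma 6 at each $x\in\Gamma$, with $r_0=N/4$ and $H_0=\{x_d>0\}$. The case $j=0$ gives $|x_d|\le C\varepsilon N$ on $\Gamma$.

If $x,y\in\Gamma$ and $K\le|x-y|<N/32$, choose $j$ with $r_{j+1}/8\le|x-y|<r_j/8$. Both points are within $C\varepsilon r_j$ of $\partial H_j$, and $|\nu_j-e_d|\le C\varepsilon$. So $|x_d-y_d|\le C\varepsilon|x-y|$. For $|x-y|\ge N/32$ this follows from the case $j=0$. For small $\varepsilon$ we conclude that
$$|x_d-y_d|\le\delta|x'-y'|+K\qquad\text{for all }x,y\in\Gamma .$$

Let $h(\xi)=\inf_{y\in\Gamma}(y_d+\delta|\xi-y'|)$, truncated from above at $\sup_\Gamma y_d$. It is $\delta$-Lipschitz, and $|y_d-h(y')|\le K$ on $\Gamma$. The parts of $Q_{N/2}$ above $h+K$ and below $h-K$ are connected and avoid $\Gamma$. So $\bar u$ is constant on each, and the $L^1$ hypothesis forces the values $1$ and $0$.

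Now let $u$ minimize $m(Q_N,1_{\{x_d>0\}})$. Put $L=N^{4/5}$ and $A=Q_{N+CL}$. Theorems A and B give $\int_A|\nabla\bar u_L|\le N^n+KN^{n-1/5}$, while $\int_A\partial_d\bar u_L\ge N^n$. Since
$$|\partial_1\bar u_L|^2\le2|\nabla\bar u_L|\,(|\nabla\bar u_L|-\partial_d\bar u_L),$$
Cauchy–Schwarz gives $\int_A|\partial_1\bar u_L|\lesssim N^{n-1/10}$. Integrating in $x_1$ from a lateral face of $A$, we obtain
$$\|\bar u-1_{\{x_d>0\}}\|_{L^1(Q_N)}\lesssim N^{d-1/10}.$$
So $u$ satisfies the hypothesis. ∎

For these minimizers, the last bound and Lemma 4 show that $\bar u=1_{\{x_d>0\}}$ in $Q_{3N/4}\cap\{|x_d|\ge KN^{1-\gamma}\}$. By (2.2) and Theorem A, it follows that
$$\|h\|_\infty\lesssim N^{1-\gamma},\qquad E(u;Q_{N/2})\le\tau(N/2)^n+KN^{n-\gamma}. \tag{5.2}$$

**Proof of Theorem C(ii).** Almost surely the events above hold for all large $N$. We may assume $\Gamma(u)\neq\emptyset$. By Lemma 5 and the compactness of $\Lambda$-minimizers [Ma, Chapter 21], every sequence of blow-downs $\bar u(r_k\,\cdot)$ has a subsequence converging in $L^1_{\rm loc}$ to an entire perimeter minimizer. For $d\le7$ such a minimizer is a half-space, $\emptyset$ or $\mathbb R^d$ [Ma, Chapter 28].

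Thus Lemma 6 applies with $x=0$ and $r_0=N$, for all large $N$. Take $r_j$ of order $\sqrt N$. For a deterministic $\alpha'>0$ and every large $r$, we obtain a half-space $H_r$ with $\|\bar u-1_{H_r}\|_{L^1(B_r)}\le r^{d-\alpha'}$.

By Lemma 4, $\Gamma(u)\cap B_{r/2}$ lies within $r^{1-\alpha}$ of $\partial H_r$, where $\alpha=\alpha'/(2d)$. In particular $\operatorname{dist}(0,\partial H_r)\le2r^{1-\alpha}$. Comparing $H_r$ with $H_{2r}$ in $B_r$ shows that their normals differ by $O(r^{-\alpha})$. So the normals converge along dyadic $r$, at this rate, to some $\nu$. The claim follows. ∎

## 6. Proof of Theorem D

Now $n\ge2$ and $\delta=1/(20d)$. Let $u$ be any binary minimizer of $m(Q_N,1_{\{x_d>0\}})$, and put $D_*=(-N/4,N/4)^n$. We write $\langle\cdot\rangle$ for the average over $x\in D_*$. By (5.2) we may cut $h$ off outside $D_*^{N^\gamma}$ so that it remains $\delta$-Lipschitz and vanishes outside a $KN^{1-\gamma}$-neighbourhood of $D_*$.

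Fix a Schwartz function $\chi\ge0$ on $\mathbb R^n$ with integral $1$ and with $\hat\chi$ supported in $B_1$. In this section $h_r=h*\chi_r$, where $\chi_r=r^{-n}\chi(\cdot/r)$. Thus $|h_r-h|\le Cr$. Define the excess
$$\operatorname{ex}(r)=N^{-n}\int_{|\xi|\le1/r}|\xi|^2|\hat h(\xi)|^2\,d\xi\le C .$$
For $s\in(0,1]$ consider the following two statements.

- $(\mathrm I_s)$: $\ \mathbb Em(Q_R,1_{\{x_d>0\}})\le\tau R^n+CR^{n-1+s}(\log R)^C$ for all $R\ge2$.
- $(\mathrm{II}_s)$: w.o.p., for every minimizer, $\operatorname{ex}(r)\lesssim r^{s-1}$ for $1\le r\le N^\gamma$.

Both are trivial for $s=1$. We show that together they imply $(\mathrm I_{s'})$ and $(\mathrm{II}_{s'})$, where $1/s'=1/s+2/n$.

This suffices. After finitely many steps $s<\varepsilon$, and $(\mathrm I_s)$ with the lower bound of Theorem A gives the first assertion of Theorem D. The second follows from Plancherel's theorem:
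$$N^{-n}\|h(\cdot+y)-h\|_2^2\le C+C\sum_{1\le r\le|y|,\ r\text{ dyadic}}r^2\operatorname{ex}(r)\lesssim|y|^{1+s}.$$

### Meshes and prisms

Let $R\in[K,N^\gamma]$ and $w$ be powers of $2$, with $w$ within a factor $2$ of $R^{n/(n+2s)}$. Then
$$w^s+(R/w)^{n/2}\le CR^{s'}. \tag{6.1}$$
We use three tilings in $D=(-R/2,R/2)^n$.

- $\mathcal T_0$ tiles $D$ by cubes of side $w$.
- $\mathcal T_1$ consists of concentric shells of widths $w,w/2,\dots,1$, starting from $\partial D$. They leave an inner cube $D'$ uncovered.
- $\mathcal T_2$ consists of concentric shells of widths $w,w,2w,\dots,R/4$, starting from $\partial D$. They fill $D$.

Each shell is tiled by cubes whose side is its width. Triangulate by coning faces from their centres, in order of increasing dimension, using the finer grid on the interface between two shells. The resulting triangulations are conforming and agree on $\partial D$. They have finitely many shapes of simplices, and their nodes lie in $\frac12\mathbb Z^n$. With $r_T=\operatorname{diam}T$,
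$$\sum_{T\in\mathcal T_1}r_T^{n-1+s}\le CR^{n-1}w^s,\qquad\sum_{T\in\mathcal T_2}r_T^{n-1+s'}\le CR^{n-1+s'}. \tag{6.2}$$

Write $[f]=1_{\{x_d>f(x')\}}$. For $f$ affine on $T$, define the prism
$$A_T=\{x'\in \operatorname{int}T,\ |x_d-f(x')|<r_T/(2d)\}.$$
All graphs below have bounded slope, apart from jumps of bounded size. If such a graph crosses a prism or cube $A$ of diameter $r$ at distance at least $r/C$ from its top and bottom, then $E([f];\partial A)\lesssim r^{n-1}$. By (2.2), changing the datum within distance $K$ of the graph changes $m(A,[f])$ by $\lesssim r^{n-1}$. We call these *boundary errors*.

**Lemma 7.** *Assume $(\mathrm I_s)$ for dyadic $R$. For a mesh simplex $T$ and an affine $f$ of bounded slope,*
$$\mathbb Em(A_T,[f])\le\tau|T|(1+|\nabla f|^2)+Kr_T^{n-1+s}.$$
*W.o.p. the same bound holds for $m(A_T,[f])$, simultaneously for all lattice translates of mesh simplices and all such $f$ with integer nodal values and $A_T\subset Q_N$.*

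*Proof.* Take a dyadic Whitney decomposition of the graph of $f$ over $T$, with sides comparable to a small multiple of the distance to its relative boundary. Discard the cubes of side less than $2$. There are at most $C(r_T/2^j)^{n-1}$ cubes of side $2^j$. The $d$-dimensional cubes that they bisect are disjoint and lie in $A_T$. By (2.3), (2.4), isotropy and $(\mathrm I_s)$, the expectation is at most
$$\tau|T|\sqrt{1+|\nabla f|^2}+K\sum_{1\le2^j\le Cr_T}(r_T/2^j)^{n-1}2^{j(n-1+s)}.$$
This gives the first claim. The second follows from Lemma 1, since there are polynomially many prisms and $n/2\le n-1$. ∎

The same tiling shows that $(\mathrm I_s)$ for dyadic $R$ implies $(\mathrm I_s)$ for all $R$.

### Convexity in the height

For continuous $f:\bar D\to[-R/4,R/4]$, let $If$ be its piecewise affine interpolant on $\mathcal T_0$. Extend $If$ to $\mathbb R^n$ by nearest-point projection onto $\bar D$, and put
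$$W(f)=\mathbb Em(Q_R,[If]).$$
This depends only on the values of $f$ at the nodes on $\partial D$.

**Lemma 8.** *There is a convex function $\widetilde W$ of the nodal values with $|W-\widetilde W|\le C$.*

*Proof.* Define $\widetilde W$ in the same way as $W$, but with the energy $E(\cdot\,;D\times\mathbb R)$. The additional edges have fixed endpoints, and by (2.4) they contribute at most $C$ in expectation.

Let $f=\mu f_1+(1-\mu)f_2$ with $\mu\in[0,1]$. For $t\in\mathbb R$ choose, measurably, a binary minimizer $u_{i,t}$ in $Q_R+te_d$ with datum $[If_i+t]$. For large $S$ put
$$U_i=\int_{-S}^Su_{i,t}\,dt-S,\qquad U=\mu U_1+(1-\mu)U_2 .$$
Let $\operatorname{tr}$ denote truncation to $[-S,S]$. If $x'\notin D$, then $U_i(x)=\operatorname{tr}(x_d-If_i(x'))$. If $x'\in D$, then
$$\operatorname{tr}(x_d-R/2)\le U_i(x)\le\operatorname{tr}(x_d+R/2).$$
Hence, for almost every $|t|<S-R$, the function $1_{\{U>t\}}$ equals $[If+t]$ at all vertices outside $Q_R+te_d$. By (2.1), convexity of $E$ and invariance under vertical translations,
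$$2(S-R)\widetilde W(f)\le\mathbb E\,E(U;D\times\mathbb R)\le2S\big(\mu\widetilde W(f_1)+(1-\mu)\widetilde W(f_2)\big).$$
Let $S\to\infty$. ∎

### Step 1: smoothed traces of the minimizer are cheap

Put $\psi(x)=R^{-n}W\big(h_w(x+\cdot)-h_w(x)\big)$, so that $0\le\psi\lesssim1$. We show that w.o.p.
$$\langle\psi\rangle\le\tau+KR^{s'-1}. \tag{6.3}$$

Points within $CR$ of $\partial D_*$ contribute $\lesssim R/N$, which is negligible. For any other $x\in D_*$ put $z=\lfloor x\rfloor$ and $A=(z,\lfloor h_w(x)\rfloor)+Q_R$. Let $A'$ be the part of $A$ above $z+D'$. For a node $y$ of $\mathcal T_1$, let $r(y)$ be the largest width of a closed shell containing $y$.

Define $f=h$ on $z+D'$. On the shells let $f$ be piecewise affine, with nodal values
$$f(z+y)=\lfloor h_{r(y)}(x+y)\rfloor .$$
Extend $f$ outside $z+D$ by projection. Its slopes, and its jump across $z+\partial D'$, are bounded.

Apply (2.3) with the cells $A'$ and the prisms over $z+T$, $T\in\mathcal T_1$. By Theorem C, $m(A',[f])\le E(u;A')$ up to a boundary error. Lemma 7 and (6.2) then give
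$$m(A,[f])\le E(u;A')+\tau\sum_{T\in\mathcal T_1}|T|\big(1+|\nabla f|_{z+T}^2\big)+KR^{n-1}w^s. \tag{6.4}$$

On $z+\partial D$, $f$ coincides with the translated $\mathcal T_0$-interpolant of the integers $\lfloor h_w(x+y)\rfloor$. There are at most $N^{C(R/w)^n}$ possibilities for this interpolant together with $A$. Apply Lemma 1 to all of them, with $t^2=(R/w)^n(\log N)^2$. Removing the rounding costs a boundary error. So w.o.p., for all $x$,
$$R^n\psi(x)\le m(A,[f])+K(R/w)^{n/2}R^{n/2}+KR^{n-1}. \tag{6.5}$$

It remains to average (6.4). A given edge meets $A'$ only for $x$ in a set of measure at most $|D'|+KR^{n-1}$. By (5.2) and $R\le N^\gamma$, the first term averages to at most $\tau|D'|+KR^{n-1}$.

Let $y,y'$ be nodes of a simplex $T$ in a shell of width $r$. The map $h\mapsto h_{r(y)}(\cdot+y)-h_{r(y')}(\cdot+y')$ is a Fourier multiplier supported in $|\xi|\le1/r$ and bounded by $Cr|\xi|$. Hence, by $(\mathrm{II}_s)$,
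$$\big\langle|\nabla f|^2_{z+T}\big\rangle\le C\operatorname{ex}(r)+Cr^{-2}\lesssim r^{s-1}.$$
By (6.2), the right side of (6.4) therefore averages to at most $\tau R^n+KR^{n-1}w^s$. Together with (6.5), (6.1) and $n/2\le n-1$, this proves (6.3).

### Step 2: proof of $(\mathrm I_{s'})$

For $y\in D$, (5.2) gives
$$|\langle h_w(x+y)-h_w(x)\rangle|\le CR\|h\|_\infty/N\lesssim1 .$$
By Lemma 8, Jensen's inequality, a boundary error and (6.3),
$$W(0)\le R^n\langle\psi\rangle+KR^{n-1}\le\tau R^n+KR^{n-1+s'} .$$
The two outer quantities are deterministic, and $W(0)=\mathbb Em(Q_R,1_{\{x_d>0\}})$. Taking $N=R^{1/\gamma}$ proves $(\mathrm I_{s'})$ for dyadic $R$, and hence for all $R$.

### Step 3: proof of $(\mathrm{II}_{s'})$

Let $L=C_1R$, with $C_1$ a large constant, and put $v=h_w*\chi_L$. Define $\psi_L(x)=R^{-n}W\big(v(x+\cdot)-v(x)\big)$. By Lemma 8, $\psi_L\le\psi*\chi_L+CR^{-n}$. Also $\langle\psi*\chi_L\rangle\le\langle\psi\rangle+KL/N$. So (6.3) gives
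$$\langle\psi_L\rangle\le\tau+KR^{s'-1}. \tag{6.6}$$

For a lower bound, put $p=\nabla v(x)$ and $f_x(y)=p\cdot y-v(x+y)+v(x)$. The mean of $f_x$ and $v(x+\cdot)-v(x)$ is $\ell_{p/2}$. By Lemma 8,
$$R^n\psi_L(x)\ge2W(\ell_{p/2})-W(f_x)-C. \tag{6.7}$$

To bound the first term, translate $Q_R$ by the vectors $(Rk,\,Rk\cdot p/2)$, $k\in\mathbb Z^n$. Pack these disjoint cubes into a very large cube bisected by the graph of $\ell_{p/2}$. By (2.3), (2.4) and Theorem A,
$$W(\ell_{p/2})\ge\tau R^n\sqrt{1+|p|^2/4}-KR^{n-1}. \tag{6.8}$$

To bound the second term, let $I_2f_x$ be the interpolant of $f_x$ on $\mathcal T_2$. It agrees with $If_x$ on $\partial D$. By (2.3), Lemma 7 with exponent $s'$ (available by Step 2), and (6.2),
$$W(f_x)\le\tau R^n+\tau\int_D|\nabla I_2f_x|^2+KR^{n-1+s'}. \tag{6.9}$$
For nodes $y,y'$ of a simplex, the identity $\nabla f_x(y)=\nabla v(x)-\nabla v(x+y)$ gives
$$\int_{\mathbb R^n}|f_x(y)-f_x(y')|^2dx\le C|y-y'|^2R^2\|D^2v\|_2^2\le C|y-y'|^2C_1^{-2}\|\nabla v\|_2^2 .$$
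The last step uses that $\hat v$ is supported in $|\xi|\le1/L$.

Since $|p|\le\delta$, we have $2\sqrt{1+|p|^2/4}-1\ge1+|p|^2/5$. Combining (6.6)–(6.9) therefore yields
$$\langle|\nabla v|^2\rangle\le CC_1^{-2}N^{-n}\|\nabla v\|_2^2+KR^{s'-1},$$
where $C$ does not depend on $C_1$. By the support property of $h$, the integral of $|\nabla v|^2$ outside $D_*$ is $\lesssim N^{n-\gamma}+LN^{n-1}\lesssim N^n/R$. For large $C_1$ we can thus absorb the first term on the right and obtain
$$N^{-n}\|\nabla v\|_2^2\lesssim R^{s'-1}.$$
Since $|\hat\chi(w\xi)\hat\chi(L\xi)|\ge1/2$ for $|\xi|\le1/(CR)$, this gives $\operatorname{ex}(CR)\lesssim R^{s'-1}$ for all dyadic $R\in[K,N^\gamma]$. The excess is bounded and nonincreasing, so $(\mathrm{II}_{s'})$ follows. This completes the proof of Theorem D. ∎

## 7. The examples are admissible

It suffices to treat large $b$, since $\Omega_b$ may be taken empty for small $b$.

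**The Poisson–Delaunay graph.** Let $\omega_z$ be the Poisson process in $z+[0,1)^d$. Let $\Omega_b$ be the event that every ball of radius $b/4$ centred in $B_{10b}$ contains a point, and that $B_{11b}$ contains at most $b^{d+1}$ points. Then $\mathbb P(\Omega_b^c)\le Ce^{-b^d/C}$.

A Delaunay edge is a chord of an empty ball. If the edge meets $B_b$, then on $\Omega_b$ that ball has radius at most $b/4$; otherwise it would contain an empty ball of radius $b/4$ centred in $B_{2b}$. This gives (H1) and (H3). For (H2), follow the Voronoi cells along a generic path close to the segment between the two vertices.

**Supercritical clusters.** Consider supercritical bond percolation or the supercritical Poisson random geometric graph. The following local uniqueness estimate is standard [PP]. With probability at least $1-Ce^{-b/C}$, the graph induced on $[-10b,10b]^d$ has exactly one component of diameter at least $b$, and this component crosses the box and meets $B_b$.

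Let $\Omega_b$ be the event that this holds at all scales $2^kb$, $k\ge0$, and that the number of points and the total weight in $B_{3b}$ are at most $b^\kappa$. On $\Omega_b$ the large components are nested, so they lie in the infinite cluster. Conversely, every vertex of the infinite cluster in $B_{3b}$ belongs to the large component at scale $b$. This gives (H1)–(H3).
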